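\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The Skyrme equation with a pion mass]{Soliton resolution for the co--rotational Skyrme equation with a pion mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
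We consider co--rotational solutions of the Skyrme model on $\R^{1+3}$ with a pion mass $m>0$. Radiation is then governed by the Klein--Gordon equation, and the exterior energy estimates behind soliton resolution in the massless case are lost. We prove two large data resolution theorems, neither of which assumes an a priori bound. For the standard mass term, every solution of degree $n$ whose energy satisfies $m(1+\E)\le c_n$ scatters to the Skyrmion of that degree. For every $m>0$ and a dense $G_\delta$ set of smooth pion potentials of mass $m$, every finite energy solution, of any size and degree, scatters to a stationary solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long time behavior of large co--rotational solutions of the Skyrme model when the pions are massive. We prove soliton resolution in two regimes. The first concerns the standard mass term, at all energies up to a small multiple of the inverse mass. The second concerns a generic mass term, with no restriction on the mass, the energy or the degree. We begin with some background.

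Wave maps from $\R^{1+3}$ to $\mathbb S^3$ can blow up in finite time \cite{Sh}, and they have no finite energy solitons. Skyrme \cite{Sk} added a quartic term to the Lagrangian in order to produce such solitons. Co--rotational \emph{Skyrmions} exist in each degree \cite{MT}, and the one of degree one is linearly stable \cite{CDSS}. Li \cite{Li} proved global regularity for large co--rotational data. Bizo\'n, Chmaj and Rostworowski \cite{BCR} conjectured that all such solutions relax to a Skyrmion.

Relaxation of this kind was first established for simpler models, using the channels of energy of Duyckaerts, Kenig and Merle \cite{DKM}. Kenig, Lawrie and Schlag \cite{KLS} treated wave maps outside a ball. Lawrie and Rodriguez \cite{LR}, whose work is our starting point, treated a semi--linear Skyrme equation derived from \cite{AN2}, assuming that a critical norm stays bounded. Recently Jeong \cite{Jeo} proved the conjecture of \cite{BCR} itself.

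All these equations are massless. In applications the Skyrme model is used with a pion mass \cite{AN1}, and this changes the problem at its root. Oscillations of frequency below $m$ do not propagate. Near spatial infinity there is therefore an infinite dimensional family of time dependent solutions which emit no radiation, and no exterior estimate can force a solution to be stationary. The sine--Gordon breather shows that for some massive equations the expected rigidity is false.

For non--integrable Klein--Gordon equations with solitons, relaxation is known near an equilibrium under a Fermi golden rule \cite{SW}, slightly above the ground state energy \cite{NS}, with damping \cite{BRS}, and for a nonlinearity concentrated at a point \cite{KK}. Breathers have been excluded in perturbative regimes \cite{De,GGSZ}. Komech \cite{Ko} has conjectured global attraction to solitons for generic equations.

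\subsection{Skyrme maps with a pion mass}
A co--rotational map has the form $U=(\cos\psi,\frac xr\sin\psi)$, where $r=|x|$ and $\psi=\psi(t,r)$. For $m>0$ let $\VV_m$ be the set of smooth, even, $2\pi$--periodic functions $V$ with
\[
V(0)=0,\qquad V''(0)=m^2,\qquad V>0\ \text{ on }(0,2\pi).
\]
These are the isospin invariant potentials on $\mathbb S^3$ with a single vacuum and pion mass $m$. With the $C^\infty$ topology, $\VV_m$ is a Baire space. The standard choice \cite{AN1} is $V=m^2(1-\cos\psi)$. The Skyrme equation is
\begin{equation}\label{sk}
(r^2+2\sin^2\psi)(\psi_{tt}-\psi_{rr})-2r\psi_r+\sin2\psi\Big(1+\psi_t^2-\psi_r^2+\frac{\sin^2\psi}{r^2}\Big)+r^2V'(\psi)=0,
\end{equation}
and the energy of $\vec\psi=(\psi,\psi_t)$ is
\[
\E(\vec\psi)=\int_0^\infty\Big[\frac{r^2+2\sin^2\psi}2(\psi_t^2+\psi_r^2)+\sin^2\psi+\frac{\sin^4\psi}{2r^2}+r^2V(\psi)\Big]dr .
\]
Let $\E_n$ denote the finite energy data of \emph{degree} $n\in\Z$, normalized by $\psi(0)=n\pi$ and $\psi(\infty)=0$. Each element of $\E_n$ has a unique global evolution, in the sense of Proposition \ref{p:cauchy}. We say that $\vec\psi$ \emph{scatters to} a stationary solution $(Q,0)\in\E_n$ as $t\to\infty$ if
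\begin{equation}\label{scat}
\|\vec\psi(t)-(Q,0)-\vec\varphi_L(t)\|_{H^1\times L^2(\R^3)}\to0
\end{equation}
for a finite energy solution $\varphi_L$ of $\varphi_{tt}-\varphi_{rr}-\frac2r\varphi_r+\frac2{r^2}\varphi+m^2\varphi=0$. The massive counterpart of the conjecture in \cite{BCR} is the following.

\begin{conj}[Soliton Resolution]\label{conj}
Let $V=m^2(1-\cos\psi)$. Every finite energy solution of \eqref{sk} scatters to a stationary solution.
\end{conj}

\begin{thm}[Main Theorem]\label{t:main}
\leavevmode
\begin{itemize}
\item[(a)] Let $V_1=1-\cos\psi$, or any other element of $\VV_1$, and let $n\in\Z$. There is $c_n>0$ with the following property. For $m>0$ and $V=m^2V_1$, the set
\[
\{\vec\psi\in\E_n:\ m(1+\E(\vec\psi))\le c_n\}
\]
contains at most one stationary solution, and every solution with data in this set scatters to it as $t\to\pm\infty$.
\item[(b)] For every $m>0$ there is a dense $G_\delta$ set $\GG\subset\VV_m$ with the following property. If $V\in\GG$, then for every $n\in\Z$ every solution with data in $\E_n$ scatters to stationary solutions $(Q^\pm,0)\in\E_n$ as $t\to\pm\infty$.
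\end{itemize}
\end{thm}

We know of no earlier result on the large data asymptotics of \eqref{sk} with $m>0$. Some comments follow.

\begin{rem}
As $m\to0$, part (a) reaches energies of order $1/m$. This is the energy of a field of amplitude one on a ball of radius $1/m$, the Compton wavelength. It is the scale at which the nonlinearity of the mass term stops being a small perturbation.
\end{rem}

\begin{rem}
In part (b) the only generic object is a function on the target, so all the models are Poincar\'e and isospin invariant. No spectral condition and no Fermi golden rule is assumed. In particular these models have no non--stationary periodic or quasi--periodic co--rotational solutions of finite energy, whatever the amplitude.
\end{rem}

\begin{rem}
Conjecture \ref{conj} remains open outside the range in (a). The set $\GG$ comes from Baire's theorem, and we do not know whether it can be taken to contain the standard potential. We do not claim in (b) that the stationary solution of a given degree is unique.
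\end{rem}

\subsection{Outline of the paper}
In Section \ref{s:5d} we use Li's change of variables \cite{Li}, in the form given in \cite{Jeo}, to rewrite \eqref{sk} as an energy sub--critical Klein--Gordon equation on $\R^{1+5}$. Section \ref{s:stat} contains the facts we need about stationary solutions. In Section \ref{s:comp} we show that every solution, minus a free wave, approaches a compact set of \emph{non--radiative} solutions. Section \ref{s:reg} shows that these are smooth. It then remains to prove that they are stationary.

Section \ref{s:small} does this in case (a). Inside the Compton radius, the third time derivative of a non--radiative solution obeys an estimate which closes by interpolation and forces near stationarity. Combined with a virial estimate at the origin, this puts the solution close to the massless Skyrmion for all time. A linear estimate finishes the argument.

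Section \ref{s:gen} treats case (b). For generic $V$, every non--radiative solution persists under all small changes of $V$. If the solution is not stationary, some null line is tangent to a level curve of $\psi$. We add to $V$ a perturbation with a weak singularity at that level. Each tangency then emits a high frequency wave along the line. These waves may cancel, because $V'$ is odd. To get around this, we choose the configuration so that all tangencies on the line keep a common level under perturbation. We compute the response of this level at the first tangency from the past, and at the last tangency from the future. The two answers have opposite signs.

\section{The $5d$ Reduction}\label{s:5d}

The degree $n$ is fixed until the final subsection. We write $\Box=\p_t^2-\p_r^2$, $\p=(\p_t,\p_r)$ and $\HH=H^1_{\rm rad}\times L^2_{\rm rad}(\R^5)$, and $\Delta$ is the Laplacian on $\R^5$. Set
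\[
S=\sin^2\psi,\qquad a(r,\psi)=\sqrt{r^2+2S},\qquad P(r,\psi)=S+\frac{S^2}{2r^2}+r^2V(\psi).
\]
Fix a smooth $\Theta(r)$ equal to $n\pi$ for $r\le1$ and to $0$ for $r\ge2$, and define
\[
B(r,\psi)=\int_{\Theta(r)}^\psi a(r,y)\,dy,\qquad \Phi=B(r,\psi)=r^2w .
\]
We describe a solution by any one of $\psi,\Phi,w$. Note that $|\Phi|\ge r|\psi-\Theta|$. For $r\le1$ we have $|\Phi|\ge\sqrt2\int_0^{|\psi-n\pi|}|\sin y|dy$, and hence
\begin{equation}\label{axis}
S\lesssim|\Phi|,\qquad|\psi-n\pi|\lesssim|\Phi|^{1/2}+|\Phi|\qquad(r\le1).
\end{equation}

Equation \eqref{sk} reads $a^2\Box\psi+aa_\psi(\psi_t^2-\psi_r^2)-2aa_r\psi_r+P_\psi=0$. By the chain rule it is equivalent to
\begin{equation}\label{Phi}
\Box\Phi+G(r,\Phi)=0,\qquad G=B_{rr}+P_\psi/a .
\end{equation}
Define $Z$, $F$ and $f$ by
\[
G=2r^{-2}\Phi+r^2Z(r,w)=(2r^{-2}+m^2)\Phi+F(r,\Phi),\qquad f=Z-m^2w=r^{-2}F .
\]
Then \eqref{Phi} becomes
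\begin{equation}\label{w}
w_{tt}-\Delta w+m^2w+f(r,w)=0 .
\end{equation}
Using $\p_\Phi=a^{-1}\p_\psi$, $B_{rr\psi}=2S/a^3$ and $2S=a^2-r^2$, one computes
\begin{equation}\label{Zw}
Z_w=G_\Phi-\frac2{r^2}=-\frac{3S}{r^2}-\frac{r^2S}{a^4}+\frac{r^2V''(\psi)}{a^2}-\frac{r^2V'(\psi)\sin2\psi}{a^4}.
\end{equation}

\begin{lem}\label{l:Z}
\leavevmode
\begin{itemize}
\item[(i)] $Z(r,0)$ is bounded and supported in $[1,2]$, and $|Z_w|\lesssim1+|w|\one_{r\le1}$. The constants depend only on $\|V\|_{C^2}$.
\item[(ii)] For $k\ge2$ and $r\le R$,
\[
|\p_w^kZ-a^{-1}(r^2/a)^kV^{(k+1)}(\psi)|\le C(k,R,\|V\|_{C^k}).
\]
\item[(iii)] For $r\ge2$ we have $|Z_w-m^2|\lesssim\psi^2(r^{-2}+\|V\|_{C^4})$.
\item[(iv)] For $r\ge R>0$, $|\Phi|\le A$ and $k\ge0$ we have $|\p_\Phi^kF|\le C_kr^{-2}$. Here $C_k$ depends on $A$, $R$ and finitely many derivatives of $V$. If $R\ge2$, only the restriction of $V$ to $[-A/R,A/R]$ enters.
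\end{itemize}
\end{lem}

\begin{proof}
Since $V'$ vanishes on $\pi\Z$, we have $|V'|\lesssim\|V\|_{C^2}|\sin\psi|$. Parts (i) and (iii) follow from \eqref{Zw}, \eqref{axis} and the evenness of $V$. For (ii), note that $\p_w=(r^2/a)\p_\psi$ preserves the algebra generated by the bounded functions
\[
r,\quad r/a,\quad \sin\psi/a,\quad\sin\psi,\quad\cos\psi,\quad V'/a,\quad V^{(j)}(\psi)\ \ (j\ge2),
\]
and that $\p_w(S/r^2)=\sin2\psi/a$ belongs to it. For (iv), use $F_\Phi=Z_w-m^2$ and $|\psi|\le A/r$ for $r\ge2$. Each application of $a^{-1}\p_\psi$ gains a factor $r^{-1}$, and for $k=2$ one also uses $V'''(0)=0$.
\end{proof}

\begin{prop}\label{p:cauchy}
The map $\vec\psi\mapsto\vec w$ is a bijection from $\E_n$ onto $\HH$, and $\|\vec w\|_\HH\le C(\E(\vec\psi),V)$. For all data in $\HH$, equation \eqref{w} has a unique solution with $\vec w\in C(\R;\HH)$ and $w\in L^{7/3}_{\rm loc}(\R;L^{14/3})$. Its energy is conserved.
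\end{prop}

These are the finite energy solutions of \eqref{sk} referred to in Theorem \ref{t:main}.

\begin{proof}
Since $2S|\psi_r|\le S\psi_r^2+S$, the energy controls the total variation of $\int_0^\psi\sin^2y\,dy$, and hence $\sup|\psi|$. Cauchy--Schwarz gives
\begin{equation}\label{strauss}
r\psi^2\le2\E .
\end{equation}
Thus $V(\psi)\gtrsim\psi^2$ for $r\ge2\E$, and the energy controls $r\psi$ in $L^2(dr)$. Moreover
\begin{equation}\label{der}
\Phi_t=a\psi_t,\qquad\Phi_r=a\psi_r+B_r,\qquad|B_r|\le|\psi-\Theta|+C\one_{[1,2]}.
\end{equation}
So $(\Phi,\Phi_t)$ is bounded in $H^1_0\times L^2(0,\infty)$. By Hardy's inequality this is the same as a bound for $\vec w$ in $\HH$. The converse follows from \eqref{der}, \eqref{axis} and Hardy's inequality.

On an interval of length $T\le1$ we have
\begin{equation}\label{interp}
\|v\|_{L^2_tL^4_x}\le T^{1/8}\|v\|_{L^\infty_tL^2_x}^{1/8}\|v\|_{L^{7/3}_tL^{14/3}_x}^{7/8}.
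\end{equation}
The Strichartz estimate on $\R^{1+5}$ \cite{LS} bounds the last norm by the energy norm of the data and the $L^1_tL^2_x$ norm of the source. With Lemma \ref{l:Z}(i), a contraction argument gives uniqueness, and existence for a time depending only on $\|\vec w(0)\|_\HH$.

With $\Gamma(r,\psi)=\int_\Theta^\psi aB_r\,dy$ we have $\frac12a^2\psi_r^2=\frac12\Phi_r^2-\frac{d}{dr}\Gamma(r,\psi)+\Gamma_r-\frac12B_r^2$. Also $\p_\Phi(\Gamma_r-\frac12B_r^2+P)=G$. Therefore
\begin{equation}\label{Ew}
\E(\vec\psi)=\int_0^\infty\Big(\frac{w_t^2+w_r^2}2+\int_0^wZ(r,y)\,dy\Big)r^4dr+\text{const}.
\end{equation}
This is the Hamiltonian of \eqref{w}. It is conserved because $f\in L^1_{\rm loc}L^2$, and global existence follows.
\end{proof}

If $\|\vec w\|_\HH\le A$, then $|\Phi|\lesssim A\min(1,r^{1/2})$, and so
\begin{equation}\label{ends}
|\psi|\le C_A/r\quad(r\ge2),\qquad|\psi-n\pi|\le C_Ar^{1/4}\quad(r\le1).
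\end{equation}
We abbreviate $f(t)=f(\cdot,w(t))$.

\begin{lem}\label{l:f}
Let $V_k\to V$ in $\VV_m$, and let $w_k$ be corresponding solutions with $\sup_t\|\vec w_k(t)\|_\HH\le A$. Uniformly in $k$, $t$ and $R\ge2$,
\begin{gather*}
\|f_k(t)\|_{L^{12/11}}+\|f_k\|_{L^1([t,t+1];L^2)}\lesssim1,\\
\|f_k(t)\|_{L^2(r>R)}\lesssim R^{-2},\qquad\|f_k(t)\|_{L^{12/11}(r>R)}\lesssim R^{-1/3}.
\end{gather*}
Along a subsequence, $\vec w_k(t)\rightharpoonup\vec w(t)$ for every $t$, where $w$ is a solution with potential $V$. Moreover $f_k(t)\to f(t)$ in $L^{12/11}$ for every $t$, and $f_k\to f$ in $L^1_{\rm loc}(\R;L^2)$.
\end{lem}

\begin{proof}
For $r\le2$ we have $|f_k|\lesssim1+w_k^2$, and we use the Sobolev inequality, \eqref{interp} and the local theory. For $r\ge2$, Lemma \ref{l:Z}(iii) gives $|f_k|\lesssim r^{-4}|\Phi_k|^3$, and $\Phi_k(t)$ is bounded in $L^2\cap L^\infty(dr)$. This proves the bounds.

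By Arzel\`a--Ascoli, a subsequence converges in $C_{\rm loc}(\R;L^q_{\rm loc})$ for $q<10/3$. By \eqref{interp} it also converges in $L^2_{\rm loc}L^4_{\rm loc}$. Together with the tail bounds, this gives the convergence of $f_k$. We may assume that $\vec w_k(0)$ converges weakly, and we pass to the limit in Duhamel's formula.
\end{proof}

We will also descend to one space dimension, by means of
\[
(\T\phi)(r)=\phi(r)-\int_r^\infty\phi(\rho)\frac{d\rho}\rho .
\]
A similar integral appears in \cite{KLS,LR}. The operator $\T$ is unitary on $L^2(0,\infty)$, with $\T^{-1}Y=Y-\frac1r\int_0^rY$; see \cite{BHS}. Integration by parts gives
\begin{equation}\label{T}
(\T\phi)'=\phi'+\phi/r,\qquad(\T\phi)''=\T(\phi''-2\phi/r^2).
\end{equation}
By Hardy's inequality $\T$ maps $H^1_0$ onto $H^1(0,\infty)$, and $\|(\T\phi)'\|_2^2=\|\phi'\|_2^2+2\|\phi/r\|_2^2$. Hence $w\mapsto\T(r^2w)$, followed by even extension, conjugates $-\Delta$ on $L^2_{\rm rad}(\R^5)$ to $-\p_x^2$ on $L^2_{\rm even}(\R)$. Note also that $\|\T\phi\|_{L^2(r>R)}\le\|\phi\|_{L^2(r>R)}$.

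Finally, we will solve wave equations inward in $r$. For $r<R$,
\begin{equation}\label{side}
\begin{split}
\phi(t,r)={}&\frac12\sum_\pm\phi(t\pm(R-r),R)-\frac12\int_{|\tau-t|<R-r}\phi_r(\tau,R)\,d\tau\\
&-\frac12\int_r^R\int_{|\tau-t|<\rho-r}\Box\phi(\tau,\rho)\,d\tau\,d\rho .
\end{split}
\end{equation}
By Gronwall's inequality, a solution of \eqref{Phi} which is independent of $t$ for large $r$ is stationary.

\section{Stationary Skyrme Maps}\label{s:stat}

\subsection{The massless Skyrmion}
The next statement is due to McLeod and Troy \cite{MT}, except for uniqueness when $|n|\ge2$, which is \cite[Theorem 1.1]{Jeo}. It is recorded in the present units in \cite[Lemma 2.1]{Jeo}, up to the symmetries $\psi\mapsto k\pi\pm\psi$.

\begin{thm}\label{t:MT}
For $V=0$, equation \eqref{sk} has exactly one finite energy stationary solution $Q_n$ of degree $n$, and $Q_0=0$. If $n\neq0$, then $Q_n=n\pi+O(r)$ as $r\to0$, $Q_n=O(r^{-2})$ as $r\to\infty$, and
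\begin{equation}\label{MT}
(r^2+2\sin^2Q_n)(Q_n')^2>2\sin^2Q_n+r^{-2}\sin^4Q_n\qquad(r>0).
\end{equation}
\end{thm}

Let $q(r)$ be the value of \eqref{Zw} at $V=0$, $\psi=Q_n$. Then $|q|\lesssim\langle r\rangle^{-6}$. Let $H=-\Delta+q$, acting on radial functions.

\begin{prop}\label{p:lin}
There is $\delta_n>0$ such that the following holds for all $m>0$. Let $\vec v\in C(\R;\HH)$ be a bounded solution of $v_{tt}+(H+m^2)v=Wv$, where $|W(t,r)|\le\delta_nr^{-2}$ and $\sup_t\|Wv\|_{L^1([t,t+1];L^2)}<\infty$. Then for every $t_0$,
\[
\|r^{-1}v\|_{L^2([t_0,\infty)\times\R^5)}\le C(m,n)\|\vec v(t_0)\|_\HH .
\]
\end{prop}

\begin{proof}
We first show that $H$ has no eigenvalue in $(-\infty,0]$. This is clear for $n=0$. For $n\ne0$ we use the convexity observed in \cite{Jeo}. Given $\xi\in C_c^\infty(0,\infty)$, define $Q^\e$ by $Q^\e(re^{\e\xi(r)})=Q_n(r)$. With $y=r\xi'$, the massless energy of $Q^\e$ is
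\[
\int_0^\infty e^{\e\xi}\Big(\frac{e_1}{1+\e y}+e_2(1+\e y)\Big)+e^{-\e\xi}\Big(\frac{e_3}{1+\e y}+e_4(1+\e y)\Big)dr,
\]
where $e_1=\frac12(rQ_n')^2$, $e_2=S$, $e_3=S(Q_n')^2$ and $e_4=S^2/2r^2$. Its second derivative at $\e=0$ is the integral of
\[
\big[(e_1+e_2)\xi^2+2(e_2-e_1)\xi y+2e_1y^2\big]+\big[(e_3+e_4)\xi^2+2(e_3-e_4)\xi y+2e_3y^2\big].
\]
By \eqref{MT}, $(rQ_n')^2>S/2$, so $e_2<4e_1$ and $e_4\le e_3$. Minimizing in $y$, we find that the first bracket is at least $\frac12e_1\xi^2$ and the second is nonnegative. The corresponding variation of $w$ is $v=-aQ_n'\xi/r$, an arbitrary test function supported away from the origin. By \eqref{Ew} and density, $H\ge\frac14a(r,Q_n)^{-2}$ as a quadratic form. This proves the claim.

There are no positive eigenvalues, and in dimension five there are no zero resonances. The limiting absorption principle \cite{Ag,Jen}, applied in the radial sector, therefore bounds $\langle r\rangle^{-2}(H-\tau)^{-1}\langle r\rangle^{-2}$ on $L^2$, uniformly in $\tau\notin[0,\infty)$. The operator $r^{-1}(-\Delta-\tau)^{-1}r^{-1}$ is also uniformly bounded \cite{KY}. Two applications of the resolvent identity give
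\[
\sup_{\tau\notin[0,\infty)}\|r^{-1}(H-\tau)^{-1}r^{-1}\|\le C_n .
\]

Take $t_0=0$ and $\delta_n=1/(2C_n)$. Let $v_0$ solve the equation with $W=0$ and with the same data as $v$. Put $\Omega=(H+m^2)^{1/2}$. The resolvent bound controls the spectral density of $H$ between the weights $r^{-1}$, so $r^{-1}\Omega^{-1/2}$ is $\Omega$--smooth in the sense of Kato \cite{Ka}. Hence $\|r^{-1}v_0\|_{L^2_{t,x}}\le C(m,n)\|\vec v(0)\|_\HH$. For $\e>0$, Plancherel's theorem in $t$ gives, on $t>0$,
\[
\|e^{-\e t}r^{-1}(v-v_0)\|_{L^2_{t,x}}\le C_n\|e^{-\e t}rWv\|_{L^2_{t,x}}\le\tfrac12\|e^{-\e t}r^{-1}v\|_{L^2_{t,x}} .
\]
The last norm is finite by Hardy's inequality. We absorb it and let $\e\to0$.
\end{proof}

\subsection{Continua of stationary solutions}

\begin{prop}\label{p:stat}
There is a dense $G_\delta$ set $\GG_n'\subset\VV_m$ such that for $V\in\GG_n'$, every compact connected set of stationary solutions in $H^1_{\rm rad}(\R^5)$ has at most one point.
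\end{prop}

\begin{proof}
Let $w$ be stationary with $\|w\|_{H^1}\le A$. Then $w_r=r^{-4}\int_0^rZ\rho^4d\rho$. Starting from $|w|\lesssim r^{-3/2}$ and iterating, we obtain $|w|\lesssim r^{-1}$, then $|w|\lesssim\log(2+1/r)$, and then $|w|+|w_r|\le C_A$ for $r\le1$. So $\sigma=w(0)$ is bounded and depends continuously on such $w$. It also determines $w$. Indeed $w=w^\sigma$, where for $\sigma\in\R$ we let $w^\sigma$ solve the preceding integral equation with $w^\sigma(0)=\sigma$. This solution exists for all $r$, because $Z_w$ is bounded away from $r=0$.

Let $\mathcal B_k$ be the set of $V$ for which $\|w^\sigma\|_{H^1}\le k$ for all $\sigma$ in some interval of length $1/k$. It is closed, by continuous dependence and Fatou's lemma. The conclusion of the proposition holds outside $\bigcup_k\mathcal B_k$. Trigonometric polynomials are dense in $\VV_m$, so it suffices to show that none of them lies in $\mathcal B_k$.

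Let $V$ be a trigonometric polynomial. For $r\le1$, both $w$ and $Z_w$ are analytic functions of $r$ and $(\psi-n\pi)/r$, including at $r=0$. It follows that $\sigma\mapsto w^\sigma\in C^1[0,R]$ is real analytic for every $R$. For $r\ge2$, $F(r,\Phi)$ is holomorphic and $O(\Phi^3)$ on a fixed disc. By the analytic implicit function theorem, the stationary solutions $\Phi$ in a small ball of $H^1(R,\infty)$ depend analytically on $\Phi(R)$. The radius of the ball is independent of $R\ge2$. In particular these solutions satisfy $\Phi'(R)=h_R(\Phi(R))$ with $h_R$ analytic.

Suppose that $\sigma_0$ is an accumulation point of $\{\sigma:\|w^\sigma\|_{H^1}\le A\}$. These solutions obey $\Phi''=(m^2+O(r^{-2}))\Phi$, so they decay exponentially, uniformly. For large $R$ they all lie in the small ball. The analytic function $\p_r\Phi^\sigma(R)-h_R(\Phi^\sigma(R))$ therefore vanishes near $\sigma_0$. Thus $w^\sigma$ is, near $\sigma_0$, an analytic curve in $H^1$ of critical points of \eqref{Ew}, and the energy is constant along it.

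If $V\in\mathcal B_k$, it follows that for some $E$ the set $\{\sigma:w^\sigma\in H^1,\ \E=E\}$ has an accumulation point. The set of its accumulation points is closed. It is also open, by the last paragraph and Proposition \ref{p:cauchy}. Finally it is bounded, which is impossible.
\end{proof}

\section{Compactness}\label{s:comp}

Let $\La=(m^2-\Delta)^{1/2}$ and $z=\La w+iw_t$. Then $\|z\|_2\simeq\|\vec w\|_\HH$ and $\p_t(e^{it\La}z)=-ie^{it\La}f(t)$. For $\chi\in C_c^\infty(\R^5)$, stationary phase shows that $\chi(D)e^{is\La}$ maps $L^1$ to $L^\infty$ with norm $O(\langle s\rangle^{-5/2})$. By interpolation,
\begin{equation}\label{disp}
\|\chi(D)e^{is\La}\|_{L^{12/11}\to L^{12}}\lesssim\langle s\rangle^{-25/12}.
\end{equation}
By Lemma \ref{l:f}, $e^{it\La}z(t)$ therefore has weak limits $z_\pm\in L^2$ as $t\to\pm\infty$. We call a solution \emph{non--radiative} if $z_+=z_-=0$. Equivalently,
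\begin{equation}\label{NR}
z(0)=i\int_0^\infty e^{is\La}f(s)\,ds=-i\int_{-\infty}^0e^{is\La}f(s)\,ds
\end{equation}
in the weak sense. This class is invariant under time translation and time reversal, and it contains the stationary solutions.

Let $\NN_A(V)$ be the set of non--radiative solutions with $\sup_t\|\vec w(t)\|_\HH\le A$. By \eqref{disp} and dominated convergence, \eqref{NR} passes to the limit in Lemma \ref{l:f}. So if $w_k\in\NN_A(V_k)$ in that lemma, then $w\in\NN_A(V)$.

\begin{prop}\label{p:comp}
Let $w$ be any solution and $b(t)=z(t)-e^{-it\La}z_+$. Every sequence $t_k\to\infty$ has a subsequence along which $b(t_k)\to z_*(0)$ in $L^2$, where $z_*$ is a non--radiative solution whose energy is at most that of $w$. In particular, the trajectory of a non--radiative solution is precompact in $\HH$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:f} to $w_k=w(t_k+\cdot)$, and call the limit $w_*$. Then $b(t_k)\rightharpoonup z_*(0)$. The energy inequality follows from Fatou's lemma and weak lower semicontinuity. With $\zeta=z(0)-z_+$ we have
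\begin{equation}\label{b}
b(t_k)=i\int_0^\infty e^{is\La}f_k(s)\,ds=e^{-it_k\La}\zeta-i\int_{-t_k}^0e^{is\La}f_k(s)\,ds .
\end{equation}
Taking weak limits, we see that $z_*$ satisfies \eqref{NR}. It remains to prove strong convergence. Fix a real radial $\chi\in C_c^\infty$ equal to $1$ for $|\xi|\le2m$.

At low frequency we use the double Duhamel argument, as in Tao \cite{Tao}. Pair the two expressions in \eqref{b}. Since $e^{it\La}b(t)\rightharpoonup0$,
\[
\|\chi(D)b(t_k)\|_2^2=o(1)-\int_0^\infty\int_{-t_k}^0\langle\chi(D)^2e^{i(s-s')\La}f_k(s),f_k(s')\rangle\,ds'ds .
\]
As $25/12>2$, dominated convergence applies. By \eqref{NR}, the limit is $\|\chi(D)z_*(0)\|_2^2$. Hence $\chi(D)b(t_k)$ converges strongly.

At high frequency we separate outgoing from incoming waves, as in Enss \cite{En}. Transfer all functions to $L^2_{\rm even}(\R)$ by means of $\T$. Let $\Pi$ be the multiplier $\one_{\xi>0}(1-\chi(\xi))$. By evenness it suffices to treat $\Pi b(t_k)$. On the support of this symbol, $\La'(\xi)\ge2/\sqrt5$. Suppose that $|s|\ge1$, $sx>0$ and $|y|<|s|/2$. Then the phase $(x-y)\xi+s\La(\xi)$ has derivative $\gtrsim|x-y|+|s|$ in absolute value. Three integrations by parts and Schur's test give
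\begin{equation}\label{enss}
\|\one_{sx>0}\,\Pi e^{is\La}\,\one_{|y|<|s|/2}\|_{L^2\to L^2}\lesssim\langle s\rangle^{-2}.
\end{equation}
With the tail bound in Lemma \ref{l:f}, this yields
\[
\|\one_{sx>0}\Pi e^{is\La}f_k(s)\|_2\lesssim\langle s\rangle^{-2}(1+\|f_k(s)\|_2).
\]
Use the first formula in \eqref{b} on $x>0$ and the second on $x<0$. The tails of the integrals are uniformly small in $L^2$, and $f_k\to f_*$ in $L^1_{\rm loc}L^2$. Finally, $\one_{x<0}\Pi e^{-it_k\La}\zeta\to0$ by \eqref{enss}. So $\Pi b(t_k)$ converges strongly.
\end{proof}

\section{Regularity of Non--radiative Solutions}\label{s:reg}

The first lemma says that regularity in an exterior region depends only on the nonlinearity in that region.

\begin{lem}\label{l:ext}
Let $\Phi$ be non--radiative and $R>0$. Suppose that $|\Phi|\le A$ for $r\ge R$, and that $|\p_\Phi^kF|\le C_kr^{-2}$ for all $k\ge0$ on $\{r\ge R,\ |\Phi|\le A\}$. Then $\p_t^j\Phi$ and $\p_r\p_t^j\Phi$ are bounded on $r\ge R$, in terms of $j,m,R,A$ and $(C_k)$ only.
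\end{lem}

\begin{proof}
For a function $\phi$, let $[\phi](t_0,\rho)$ be the $L^2(dt)$ norm of $\phi(t,\rho+\frac12|t-t_0|)$. Set
\[
\|\phi\|_{\mathcal X}=\sup_{t_0}\|[\phi](t_0,\cdot)\|_{L^\infty(R,\infty)},\qquad\|\phi\|_{\mathcal Y}=\sup_{t_0}\|[\phi](t_0,\cdot)\|_{L^1(R,\infty)} .
\]
Convolution in $t$ with an $L^1$ function is bounded in both norms. Let $\Phi^h=\Phi-\theta*_t\Phi$, where $\hat\theta\in C_c^\infty$ equals $1$ on $[-\omega_0,\omega_0]$, and put $\phi=\p_t^j\Phi^h$. Then $\phi=\vartheta*_t\phi_t$ for a kernel with $\|\vartheta\|_1\lesssim1/\omega_0$. Fix $\omega_0$ so that $\|\vartheta\|_1\le1/(2m)$. We claim that
\begin{equation}\label{wedge}
\|\p\phi\|_{\mathcal X}+\|\phi\|_{L^\infty(r\ge R)}\lesssim\|g\|_{\mathcal Y},\qquad g=(\Box+m^2)\phi .
\end{equation}

It suffices to prove this after mollifying in $t$. Then $\phi(t)$ is bounded in $H^2(R,\infty)$, and $\phi_t(t)$ has uniformly small $L^2$ tails by Proposition \ref{p:comp}. Integrate the identity
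\[
g\phi_r=\p_t(\phi_t\phi_r)-\tfrac12\p_r(\phi_t^2+\phi_r^2-m^2\phi^2)
\]
over $\{|t-t_0|\le T,\ r\ge\rho+\frac12|t-t_0|\}$. The terms at $t=t_0\pm T$ are $o(1)$ as $T\to\infty$, uniformly in $t_0$ and $\rho$. The integrand on the lateral boundary is at least $\frac14|\p\phi|^2-\frac12m^2\phi^2$. Let $X_T<\infty$ be defined like $\|\p\phi\|_{\mathcal X}$, with $t$ restricted to $|t-t_0|\le T$. Using $\phi=\vartheta*_t\phi_t$, we obtain
\[
\tfrac14X_T^2\le\tfrac18X_T^2+X_T\|g\|_{\mathcal Y}+o(1).
\]
This bounds $\|\p\phi\|_{\mathcal X}$, and hence $\|\phi\|_{\mathcal X}$. The Sobolev inequality on the lateral boundary completes the proof of \eqref{wedge}.

Now $g$ is the high frequency part of $-\p_t^j(2r^{-2}\Phi+F)$, and $\|r^{-2}\|_{\mathcal Y}<\infty$. This settles $j=0$. Suppose that $\p_t^i\Phi$ is bounded for $i<j$ and that $\|\p_t^j\Phi^h\|_{\mathcal X}<\infty$. By the chain rule,
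\[
|\p_t^j(2r^{-2}\Phi+F)|\lesssim r^{-2}(1+|\p_t^j\Phi^h|),
\]
which lies in $\mathcal Y$. So \eqref{wedge} continues the induction. The equation then bounds $\p_r^2\p_t^j\Phi$, and interpolation bounds $\p_r\p_t^j\Phi$.
\end{proof}

By Lemma \ref{l:Z}(iv) and \eqref{Phi}, non--radiative solutions are thus smooth for $r>0$. If $V_k\to V$, then any sequence $\psi_k\in\NN_A(V_k)$ has a subsequence converging in $C^\infty(\R\times(0,\infty))$ to an element of $\NN_A(V)$.

We also need a sharp count of derivatives. Extend all functions evenly to $(t,x)\in\R^2$, with $r=|x|$, and put
\[
\al=\tfrac12(t-x),\qquad\be=\tfrac12(t+x),\qquad\text{so that}\quad\Box=\p_\al\p_\be,\quad\p_t=\tfrac12(\p_\al+\p_\be).
\]
A derivative is called \emph{mixed} if it contains both $\p_\al$ and $\p_\be$.

Fix $A$, an integer $N\ge4$ and $c_*>0$. A family of pairs $(V,\psi)$ with $\psi\in\NN_A(V)$ is \emph{$N$--tame} if:
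\begin{itemize}
\item $V$ is bounded in $C^N(\R)$, and in $C^k[-c_*,c_*]$ for every $k$;
\item $V^{(N+1)}=\mu+O(1)$, where $\mu$ is smooth and periodic, is bounded in $L^1(0,2\pi)$, and vanishes within distance $c_*$ of $\pi\Z$.
\end{itemize}
A single pair is $N$--tame for every $N$, with $\mu=0$.

\begin{lem}\label{l:ray}
For an $N$--tame family, $\p\p_t^j\Phi$ is uniformly bounded on $r>0$ for $j<N$. On each strip $0<r_1\le r\le r_2$ the following hold uniformly.
\begin{itemize}
\item[(i)] The derivatives of $\psi$ of order at most $N$, and its mixed derivatives of order $N+1$, are bounded.
\item[(ii)] On line segments of bounded length, $\int|\mu(\psi)|(d\psi/ds)^2ds=O(1)$.
\item[(iii)] With $h=r^2a^{-1}\mu(\psi)\psi_t^N$,
\[
2^{-N}a\,\p_\al^{N+1}\psi(\al,\be)=-\int_{-\infty}^\be h(\al,\be')\,d\be'+O(1)=\int_\be^\infty h(\al,\be')\,d\be'+O(1).
\]
The same holds with the roles of $\al$ and $\be$ exchanged.
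\end{itemize}
\end{lem}

\begin{proof}
For a large $R>r_2$, Lemmas \ref{l:Z}(iv) and \ref{l:ext} bound every $\p_t^j\Phi$ and $\p_r\p_t^j\Phi$ uniformly on $r\ge R$. By \eqref{ends}, $h$ is supported in a fixed strip inside $0<r<R$. Let $\chi(r)$ equal $1$ on $[0,R]$ and $0$ beyond $R+1$. Put $\phi_j=\chi\p_t^j\Phi$ and $Y_j=\T\phi_j$. By \eqref{T}, on $r>0$,
\[
\Box Y_j=\T g_j,\qquad g_j:=(\Box+2r^{-2})\phi_j=-\chi\p_t^j(r^2Z)+O(\one_{[R,R+1]}).
\]
If $|g_j|\le\gamma(r)$, then integration along characteristics from $r=R+1$ gives $|\p Y_j|\lesssim\int_r^{R+1}\gamma$. If $\phi_j$ is bounded, then
\[
\phi_j=Y_j-\frac1r\int_0^rY_j=\frac1r\int_0^r\rho\,\p_rY_j\,d\rho .
\]
Write $\lambda=\log(2+1/r)$. For bounded $\phi_j$ we obtain two implications:
\begin{equation}\label{imp}
\begin{split}
g_j=O(r^{-1})&\ \Longrightarrow\ \phi_j=O(r\lambda),\\
g_j=O(\lambda^2)&\ \Longrightarrow\ \phi_j=O(r),\ \ \p\phi_j=O(1).
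\end{split}
\end{equation}
If $\phi_i$, $\phi_{i+2}$ and $g_i$ are bounded, then solving $\p_r^2\phi_i-2r^{-2}\phi_i=\phi_{i+2}-g_i$ by variation of constants gives
\begin{equation}\label{ode}
\phi_i=O(r^2\lambda),\qquad\p_r\phi_i=O(r\lambda).
\end{equation}

We show by induction on $j<N$ that $\phi_j=O(r)$ and that $\p\phi_j$ and $g_j$ are bounded. For $j=0$ we have $|g_0|\lesssim1+\Phi^2/r^2$ and $\Phi=O(r^{1/2})$. The two implications in \eqref{imp}, used in turn, give the claim. For $j\ge1$, the previous step shows that $\phi_j$ is bounded, and \eqref{ode} holds for $i\le j-2$. The derivative $\p_t^j(r^2Z)$ is $Z_w\p_t^j\Phi$ plus multiples of
\[
r^{2-2k}\,\p_w^kZ\prod_{l=1}^k\p_t^{j_l}\Phi,\qquad k\ge2,\quad j_l\ge1,\quad\sum j_l=j .
\]
By Lemma \ref{l:Z}(ii) these products are bounded. Indeed each factor $\p_t^{j_l}\Phi$ is $O(r)$ if $k=2$, and is $O(r^2\lambda)$ if $k\ge3$. Hence $|g_j|\lesssim1+|\phi_j|/r$, and \eqref{imp} again gives the claim.

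The remaining derivatives of order at most $N$ are bounded by \eqref{Phi}. On the strip, $\p_\al\p_\be\Phi=-G(r,\Phi)$ is then bounded in $C^{N-1}$. This proves (i). For (ii), write $|\mu(\psi)|\frac{d\psi}{ds}=\frac d{ds}\int_0^\psi|\mu|$ and integrate by parts.

For $j=N$ we have $Z_w=O(\lambda)$ by \eqref{ode}, so the same expansion gives $g_N=-h+O(\lambda)$. For each single pair, the induction runs to all orders. Then \eqref{ode} shows that $\p_rY_N=\p_r\phi_N+\phi_N/r\to0$ as $r\to0$. Thus $\p_\al Y_N$ is continuous across $x=0$, and it vanishes for $|x|\ge R+1$. Consequently
\[
\p_\al Y_N(\al,\be)=\int_{-\infty}^\be\T g_N\,d\be'=-\int_\be^\infty\T g_N\,d\be' .
\]
The $O(\lambda)$ part of $g_N$ contributes $O(1)$. The nonlocal part of $\T h$ contributes at most a constant times $\iint|h|\,dt\,dr$, taken over a time interval of bounded length. This is $O(1)$ by (ii), applied to the lines $r=\text{const}$.

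It remains to compare $\p_\al Y_N$ with $\p_\al^{N+1}\psi$ on the strip. The function $\phi_N-Y_N=\int_r^\infty\phi_N\,d\rho/\rho$ has a bounded $r$--derivative. Its $t$--derivative is bounded too: write $\phi_{N+1}=\p_r^2\phi_{N-1}+O(1)$ and integrate by parts. Finally, (i) gives $\p_\al\p_t^N\Phi=2^{-N}a\,\p_\al^{N+1}\psi+O(1)$. The reflection $x\mapsto-x$ exchanges $\al$ and $\be$.
\end{proof}

\section{Rigidity Below the Compton Scale}\label{s:small}

In this section $V=m^2V_1$, and constants are independent of $m$ and of the energy.

\begin{prop}\label{p:small}
There is $c_n>0$ such that at most one non--radiative solution of degree $n$ satisfies $m(1+\E)\le c_n$. By translation invariance, such a solution is stationary.
\end{prop}

Consider a sequence of masses and non--radiative solutions with $m(1+\E)\to0$. We suppress the index. By \eqref{Zw}, $|G_\Phi|\le2r^{-2}+Cm^2$. Fix $\rho_0\in(0,1)$ so small that, with $L=\rho_0/m$,
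\begin{equation}\label{G}
|G_\Phi|\le3r^{-2}\quad(0<r\le L).
\end{equation}
For $2\le r\le L$ we also have $|\p_\Phi^2G|\lesssim r^{-3}$ and $|\p_\Phi^3G|\lesssim r^{-4}$. Let $\e>0$ be a small constant, and let $R$ be the least number $\ge2$ such that $|\psi|\le\e$ for all $t$ and all $r\ge R$. By \eqref{strauss}, $R/L\to0$.

\subsection{Step 1: near stationarity in the exterior}

\begin{lem}\label{l:slow}
The quantity $|\Phi_t|+r|\Phi_{tt}|$ tends to $0$ uniformly on $\R\times[R,L]$. Moreover $|\Phi_r|+r|\Phi_{rr}|\lesssim1$ there.
\end{lem}

\begin{proof}
For $r\ge L$ we have $|\psi|\le1$, so
\begin{equation}\label{far}
m^2r^2\psi^2\le2m^2\int_r^\infty|\psi\psi_r|\rho^2d\rho\lesssim m\E .
\end{equation}
The function $m\Phi(t/m,r/m)$ solves an equation of the form \eqref{Phi} with unit mass, in which $a$ is replaced by $(r^2+2m^2S)^{1/2}$. By \eqref{Zw}, its nonlinearity satisfies the hypothesis of Lemma \ref{l:ext} on $r\ge\rho_0$, uniformly in $m$. The proof of that lemma uses only these bounds and the precompactness of the trajectory. By \eqref{far} the rescaled function tends to $0$ uniformly on $r\ge\rho_0$. Interpolation then gives
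\[
\delta:=\sup_t\big(L^2|\p_t^3\Phi|+L^3|\p_r\p_t^3\Phi|\big)(t,L)\to0 .
\]

Let $M_j$ be the supremum of $r^{j-1}|\p_t^j\Phi|$ on $\R\times[R,L]$. These numbers are finite, and $M_0\le2\e$. The Landau--Kolmogorov inequality in $t$ gives
\[
M_1\lesssim M_0^{2/3}M_3^{1/3},\qquad M_2\lesssim M_0^{1/3}M_3^{2/3}.
\]
Differentiating \eqref{Phi} three times, we find
\[
r^4|\Box\p_t^3\Phi|\le3M_3+C(M_1M_2+M_1^3)\le(3+C\e)M_3 .
\]
Since $\int_r^\infty(\rho-r)\rho^{-4}d\rho=\frac16r^{-2}$, formula \eqref{side} yields $M_3\le\delta+(\frac12+C\e)M_3$. For small $\e$ it follows that $M_3\to0$, and hence $M_1,M_2\to0$. The bounds for $\Phi_{rr}$ and $\Phi_r$ follow from \eqref{Phi} and interpolation.
\end{proof}

\subsection{Step 2: the energy near the origin}

\begin{lem}\label{l:core}
For a small constant $r_0$, the quantity $K(t)=\frac12\int_0^{r_0}|\p\Phi|^2dr$ satisfies $\sup_tK\lesssim R^6$.
\end{lem}

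\begin{proof}
Let $M=1+\sup_t(|\Phi|+|\p\Phi|)(t,r_0)$. In this paragraph and the next, constants are independent of $r_0\in(0,1)$. On $(0,r_0)$, \eqref{axis} gives $|B_r|+r|B_{rr}|\lesssim1+|\Phi|$. Also, in $L^2(0,r_0)$,
\[
\|1+|\Phi|\|\lesssim1+r_0K^{1/2},\qquad\|S/r\|\lesssim K^{1/2}.
\]
By \eqref{der}, the energy $\E_{\rm loc}$ in $r<r_0$ satisfies $1+\E_{\rm loc}\simeq1+K$ when $r_0$ is small. Its time derivative is the flux $a^2\psi_t\psi_r$ at $r_0$, which is $O(M^2)$. Hence
\begin{equation}\label{K}
K(t)\lesssim M^2+\int_t^{t+1}K .
\end{equation}

Let $I(t)=\int_0^{r_0}r\Phi_t\Phi_r\,dr$, so that $|I|\le r_0K$. By \eqref{Phi},
\[
I'=-K+O(M^2)-\int_0^{r_0}r\Phi_rG\,dr .
\]
There are no boundary terms at $r=0$, by Lemma \ref{l:ray}. Now $G=S\sin2\psi/(r^2a)+O((1+|\Phi|)/r)$. Using \eqref{der}, we get
\[
r\Phi_rG=\frac{\p_r(S^2)}{2r}+O\big((1+|\Phi|)(|\Phi_r|+S/r)\big).
\]
The first term has a nonnegative integral, as one sees by integrating by parts. For small $r_0$ this gives $I'\le-\frac12K+CM^2$, and so $\int_t^{t+1}K\le4r_0\sup K+CM^2$. With \eqref{K}, we conclude that $\sup K\lesssim M^2$.

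Fix such an $r_0$. By Lemma \ref{l:slow}, $|\Phi|+R|\p\Phi|\lesssim R$ at $r=R$. By \eqref{G}, $|G|\le3r^{-2}|\Phi|+C\one_{[1,2]}$. As in that lemma, \eqref{side} gives $r^2|\Phi|\lesssim R^3$ for $r_0\le r\le R$. Integration along characteristics then gives $M\lesssim R^3$.
\end{proof}

\subsection{Step 3: convergence to the massless Skyrmion}

\begin{lem}\label{l:conv}
The radii $R$ are bounded, and $\psi\to Q_n$ uniformly on $\R\times[r_1,r_2]$ for all $0<r_1<r_2$.
\end{lem}

\begin{proof}
We use the following fact twice. If $\phi=O(r)$ solves $\phi''=(2+O(\e^2))r^{-2}\phi$ for large $r$, then comparison with $r^{-1/2}$ and $r^{3/2}$ gives
\begin{equation}\label{dec}
\phi=O(r^{-1/2}),\qquad\phi'=O(r^{-3/2}).
\end{equation}

Suppose that $R\to\infty$ along a subsequence. After time translations, $|\psi(0,R)|\to\e$. The functions $R^{-1}\Phi(Rt,Rr)$ solve equations which converge locally uniformly to $\Box\phi+r^{-1}\sin(2\phi/r)=0$. By Lemma \ref{l:slow}, a subsequence converges in $C^1_{\rm loc}$ on $r\ge1$ to a stationary solution $r\varphi(r)$ with $|\varphi|\le|\varphi(1)|=\e$. Continue $\varphi$ to $r>0$ as a solution of $(r\varphi)''=r^{-1}\sin2\varphi$. By \eqref{side} and Gronwall's inequality, the convergence holds on all of $r>0$.

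The function $D=\frac12(r\varphi')^2-\sin^2\varphi$ vanishes at infinity, by \eqref{dec}. It satisfies $rD'=-(r\varphi')^2\le-2D$. So $D>0$, and $|\varphi'|\gtrsim r^{-2}$ for $r\le1$. Since $|(r\varphi)''|\le1/r$, it follows that $r\varphi\to\gamma\neq0$ and $r(r\varphi)'\to0$ as $r\to0$. Assume that $\gamma>0$, the other case being symmetric.

Let $\Phi^0=\int_0^\psi a\,dy$. It equals $\Phi$ for $r\ge2$, and it differs from $\Phi$ by $O(1)$ everywhere. It solves \eqref{Phi} with $\Theta$ replaced by $0$, and for this choice $B_{rr}$ has the sign of $\Phi^0$. Hence
\[
\Box\Phi^0\le C(r^{-1}+r^{-2})\qquad\text{wherever }\Phi^0\ge0\text{ and }r\le L .
\]
Apply \eqref{side} from the radius $\rho_1R$, where $\rho_1$ is a small constant. By a continuity argument in $r$,
\[
\Phi^0(t,r)\ge\tfrac12\gamma R-C\log(R/r)\qquad\text{for }|t|\le r\le\rho_1R,
\]
as long as the right side is positive. In particular $\Phi(0,R^{-5})\gtrsim R$. But Lemma \ref{l:core} gives $\Phi(0,R^{-5})^2\le2R^{-5}K(0)\lesssim R$. This contradiction shows that $R$ is bounded.

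By Lemmas \ref{l:slow} and \ref{l:core} and formula \eqref{side}, $(\Phi,\Phi_t)$ is now bounded in $H^1\times L^2(0,r_2)$ for each $r_2$, uniformly in time. Any sequence of time translates thus has a locally uniform subsequential limit, which solves the massless equation. By Lemma \ref{l:slow} the limit is independent of $t$ for large $r$, so it is stationary. By \eqref{axis} and \eqref{dec} it has finite energy and degree $n$. By Theorem \ref{t:MT} it equals $Q_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small}]
If the proposition fails, there are two sequences $w\ne\tilde w$ as above, with the same masses. The difference $v=w-\tilde w$ solves
\[
v_{tt}+(H+m^2)v=Wv,\qquad W=q+m^2-\int_0^1Z_w(r,\tilde w+sv)\,ds .
\]
For $r\le r_0$, Lemmas \ref{l:core} and \ref{l:conv} give $r^2|W|\lesssim r^{1/2}$. For large $r$, Lemma \ref{l:Z}(iii) and \eqref{far} give $r^2|W|\le C(\e^2+r^{-4})+o(1)$, with $C$ independent of $\e$. In between, $W\to0$ uniformly by Lemma \ref{l:conv}. If $\e$ was chosen small enough, Proposition \ref{p:lin} therefore applies to a late term of the sequence.

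For this term, $r^{-1}v\in L^2(\R^{1+5})$. If $t_k\to-\infty$, then the limits of $w(t_k+\cdot)$ and $\tilde w(t_k+\cdot)$ given by Lemma \ref{l:f} coincide, so $\vec v(t_k)\rightharpoonup0$. By Proposition \ref{p:comp} the convergence is strong. Proposition \ref{p:lin} with $t_0=t_k$ now gives $v=0$, a contradiction.
\end{proof}

\section{Rigidity for Generic Potentials}\label{s:gen}

We now fix $m>0$ and prove the following.

\begin{prop}\label{p:gen}
There is a dense $G_\delta$ set $\GG_n\subset\VV_m$ such that for $V\in\GG_n$, every non--radiative solution of degree $n$ is stationary.
\end{prop}

We work in the $(\al,\be)$--plane of Section \ref{s:reg}. The null lines $\al=\text{const}$ and $\be=\text{const}$ through a point $p$ are denoted by $\ell^+(p)$ and $\ell^-(p)$. Let $\psi$ be non--radiative, and call $d=\operatorname{dist}(\psi,2\pi\Z)$ its \emph{level}. A level is \emph{admissible} if it lies in $(0,\pi)\setminus\{\pi/2\}$. By \eqref{ends}, the points with level near a given admissible one lie in a strip $0<r_1\le r\le r_2$, uniformly over $\NN_A(V)$ and over $V$.

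A \emph{tangency} on a null line is a point with $x\ne0$ at which the derivative of $\psi$ along the line vanishes. Its \emph{order} is the order of this zero. A \emph{turning point} is a point $p$ of admissible level, with $\psi_t(p)\ne0$, which is a tangency of finite odd order on $\ell^+(p)$.

\subsection{Step 1: existence of turning points}
Call a null line \emph{good} if all its tangencies of admissible level have finite order.

\begin{lem}\label{l:good}
Almost every null line is good.
\end{lem}

\begin{proof}
By symmetry we consider the lines $\al=\text{const}$. Suppose that $\p_\be^j\psi(p)=0$ for all $j\ge1$ and that $\sin2\psi(p)\ne0$. Assume in addition that $\p_\al\p_\be^j\psi(p)=0$ for all $j\ge1$. Then $\psi$ and $\psi_\al$ are constant to infinite order along $\ell^+(p)$. By \eqref{sk}, the Laurent polynomial
\[
x\mapsto x\psi_\al(p)+\sin2\psi(p)\big(1+x^{-2}\sin^2\psi(p)\big)+x^2V'(\psi(p))
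\]
has a zero of infinite order. This is impossible, since its constant term is nonzero.

So some $g=\p_\be^j\psi$ has $g=g_\be=0$ and $g_\al\ne0$ at $p$. Then $\al(p)$ is a critical value of $\al$ on the curve $\{g=0,\ g_\al\ne0\}$. Sard's theorem, applied for each $j$, finishes the proof.
\end{proof}

\begin{lem}\label{l:turn}
A non--radiative solution which is not stationary has a turning point $p$ for which $\ell^+(p)$ is good.
\end{lem}

\begin{proof}
Assume that there is no such point. We show in three stages that $\psi$ is stationary.

\emph{We have $|\psi_t|\le|\psi_r|$.} Otherwise there is a regular value $c\notin\frac\pi2\Z$ of $\psi$ whose level set is spacelike at some point. Parametrize the component through this point by arclength $s\in\R$, periodically if it is closed. At that point $\al'\be'<0$. If $\al$ and $\be$ were both monotone in $s$, then $x=\be-\al$ would be unbounded, contrary to \eqref{ends}. After reflecting in $x$ if necessary, $\al$ is not monotone.

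On some arc, $\al$ then has an extremal value $\al_*$ different from its values at both ends. Suppose it is a minimum; the other case is the same. A component of the set where the minimum is attained is a point or a segment of the line $\al=\al_*$. On it $\psi_\be=0$, and so $\psi_t=\frac12\psi_\al\ne0$. A slightly longer arc is a graph $\al=g(\be)$, $\be_1\le\be\le\be_2$, with $g(\be_1),g(\be_2)>\al_*$. We may assume that it lies in a rectangle where $\psi_\al$, $\psi_t$ and $\sin2\psi$ do not vanish.

Choose a good line with $\al$ slightly larger than $\al_*$. On it, $\psi-c$ has one sign at $\be_1$ and $\be_2$, and the opposite sign somewhere in between. So $\psi$ has an interior extremum on this segment. That is a turning point, contrary to our assumption.

\emph{We have exponential decay at every rate $\kappa<m$.} For $r\ge2$, the first stage and \eqref{der} give $\Phi_t^2-\Phi_r^2\le C|\Phi|$. Apply $\Box$ to $(\Phi^2+\delta^2)^{1/2}$ and let $\delta\to0$. The term containing $\Phi_t^2-\Phi_r^2$ is at most $C\delta^2|\Phi|(\Phi^2+\delta^2)^{-3/2}$, which tends to $0$ boundedly. Hence, in distributions,
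\[
\Box|\Phi|+(m^2-Cr^{-2})|\Phi|\le0 .
\]
Let $M(r)=\int|\Phi(t,r)|\operatorname{sech}(\e(t-t_0))\,dt$, where $\e^2<m^2-\kappa^2$. This function is bounded, and $M''\ge\kappa^2M$ for large $r$. So $M\lesssim e^{-\kappa r}$, uniformly in $t_0$. By interpolation with Lemma \ref{l:ext}, and by the equation, $|\Phi|+|\p\Phi|\lesssim e^{-\kappa r}$ for every $\kappa<m$.

\emph{The solution is stationary.} Fix $\kappa\in(m/2,m)$. The function $Y=\T\Phi$ solves $Y_{rr}=(\p_t^2+m^2)Y+\T F$, and $\T F=O(e^{-3\kappa r})$. For $y>0$ let
\[
k_y(t)=\tfrac12I_0\big(m\sqrt{y^2-t^2}\big)\one_{|t|<y},\qquad\hat k_y(\omega)=\frac{\sinh(y\sqrt{m^2-\omega^2})}{\sqrt{m^2-\omega^2}},
\]
where $I_0$ is the modified Bessel function. Then $\|k_y\|_1=m^{-1}\sinh my$. Define
\[
Y^1(\cdot,r)=\int_r^\infty k_{\rho-r}*_t\T F(\cdot,\rho)\,d\rho .
\]
Let $\hat\theta\in C_c^\infty(\R\setminus\{0\})$. The $L^1$ norms of $k_y*\theta$ and $\p_yk_y*\theta$ are $O(e^{\kappa'y})$ for some $\kappa'<m$. Pair the equation for $Y$ with $k_{\rho-r}*\theta$ and integrate over $\rho>r$. The boundary terms at infinity vanish by the second stage, and we get $\int(Y-Y^1)(t,r)\theta(t)\,dt=0$.

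Thus the bounded function $(Y-Y^1)(\cdot,r)$ has Fourier support in $\{0\}$, and so it is constant. Hence $Y_t=Y_t^1$. Let $M_R=\sup_{t,\,r\ge R}e^{\kappa r}|\Phi_t|$. Since $|\p_tF|\lesssim e^{-2\kappa r}|\Phi_t|$, we have $|Y_t|\lesssim M_Re^{-3\kappa r}$ for $r\ge R$. For exponentially decaying functions, $\Phi_t=Y_t+\frac1r\int_r^\infty Y_t$. Therefore $M_R\lesssim e^{-2\kappa R}M_R$, and $M_R=0$ for large $R$.
\end{proof}

\subsection{Step 2: a persistent configuration}
The next lemma is an instance of Fort's theorem \cite{Fo}. Neighborhoods of solutions are taken in $C^\infty(\R\times(0,\infty))$.

\begin{lem}\label{l:fort}
There is a dense $G_\delta$ set $\GG_n\subset\VV_m$ with the following property. Let $V_0\in\GG_n$, $A\in\N$ and $\psi_0\in\NN_A(V_0)$. Then every neighborhood of $\psi_0$ meets $\NN_A(V)$ for all $V$ sufficiently close to $V_0$.
\end{lem}

\begin{proof}
Let $\mathcal U$ run through a countable base of the topology. By the compactness noted after Lemma \ref{l:ext}, the sets $\{V:\NN_A(V)\cap\overline{\mathcal U}\ne\emptyset\}$ are closed. Their boundaries are closed and nowhere dense. Let $\GG_n$ be the complement of the union of these boundaries. Given a neighborhood of $\psi_0$, choose $\mathcal U\ni\psi_0$ with closure inside it. Then $V_0$ is an interior point of the corresponding set.
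\end{proof}

From now on we assume that Proposition \ref{p:gen} fails for this set $\GG_n$.

\begin{lem}\label{l:conf}
There exist $V_0\in\GG_n$, $A\in\N$, $\psi_0\in\NN_A(V_0)$, a neighborhood $\mathcal O$ of $\psi_0$, an admissible level $c_0$, compact intervals $I$ and $J_1<\dots<J_s$, positive integers $k_j,\hat k_j$, and $\e_0>0$, such that the following holds for all $V\in\GG_n$ and $\psi\in\NN_A(V)\cap\mathcal O$.
\begin{itemize}
\item[(i)] The box $I\times J_j$ avoids $x=0$. In it the level is admissible, $|\psi_t|\ge\e_0$ and $|\p_\be^{k_j+1}\psi|\ge\e_0$. There is a smooth $\be_j:I\to J_j$, staying at distance $\ge\e_0$ from $\p J_j$, such that $\psi_\be(\al,\cdot)$ has a zero of order $k_j$ at $\be_j(\al)$.
\item[(ii)] The level $c(\al)=d(\al,\be_j(\al))$ does not depend on $j$. It takes the value $c_0$ in the interior of $I$.
\item[(iii)] If $\al\in I$, $\be\notin\bigcup J_j$ and $|d-c_0|\le\e_0$, then $|\psi_\be|\ge\e_0$.
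\item[(iv)] For each $j$, one of two alternatives holds.
\begin{itemize}
\item[(A)] If $\be\in\be_j(I)$ and $|d-c_0|\le\e_0$, then $|\psi_\al|\ge\e_0$.
\item[(B)] There is a smooth curve $\al=\al_j(\be)$, $\be\in\be_j(I)$, in a fixed compact set avoiding $x=0$, on which $\psi_\al(\cdot,\be)$ has a zero of order $\hat k_j$ and $|\p_\al^{\hat k_j+1}\psi|\ge\e_0$. Its level $\hat c_j(\be)$ satisfies $\hat c_j\circ\be_j=c$.
\end{itemize}
\end{itemize}
\end{lem}

\begin{proof}
For a null line $\ell$ and an admissible level $c$, let $\nu(\ell,c)$ be the sum of the orders of the tangencies on $\ell$ of level $c$. It is finite if $\ell$ is good. We first record a stability principle.

Suppose that $\nu(\ell,c)<\infty$, and perturb $\psi$, $\ell$ and $c$ slightly, keeping the bound $A$. By compactness, each new tangency of the new level is close to an old one. By Rolle's theorem, the new tangencies near an old one of order $k$ have total order at most $k$. So $\nu$ does not increase. Suppose that $\nu$ stays the same. Then the total order near each old tangency is exactly $k$, and all these tangencies have the new level. Two consecutive critical points of a function of one variable have different values. Hence \emph{each old tangency continues as a single tangency of the same order, at the new level.} This tangency is the unique nearby zero of the $k$th derivative of $\psi$ along the line. By the implicit function theorem, it depends smoothly on the line.

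Consider all triples $(V,\psi,p)$ with $V\in\GG_n$, $\psi$ non--radiative and $p$ a turning point. Put $\nu_1=\nu(\ell^+(p),d(p))$. By Lemma \ref{l:turn}, the minimum of $\nu_1$ is finite. For a triple attaining this minimum, let $p_1,\dots,p_s$ be the tangencies counted by $\nu_1$, ordered by $\be$, with orders $k_j$. Put
\[
\nu_2=\sum_j\nu(\ell^-(p_j),d(p)).
\]
Since $\psi_\be$ changes sign at $p$, every nearby solution has a turning point near $p$ on every nearby line. If its potential lies in $\GG_n$, then $\nu_1$ cannot decrease. The stability principle gives curves $\be_j(\al)$ with a common level $c(\al)$. On each of them $|c'|=|\psi_\al|=2|\psi_t|$. This is nonzero near $p$, and so it is nonzero near every $p_j$.

Next we move $\al$, keeping $\psi$ fixed, to make $\nu_2$ finite. On an open dense set of $\al$, each $\be_j$ is either locally constant or has nonzero derivative. In the first case, Sard's theorem shows that for almost every $\al$ there is no tangency of level $c(\al)$ on the fixed line $\be=\be_j$. In the second case, the line $\be=\be_j(\al)$ is good for almost every $\al$. So $\nu_2<\infty$ for some $\al$.

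Among the triples minimizing $\nu_1$, choose $(V_0,\psi_0,p)$ minimizing $\nu_2$, and let $c_0=d(p)$. For nearby triples neither $\nu_1$ nor any term of $\nu_2$ can change. We take alternative (A) if the $j$th term of $\nu_2$ is zero. Otherwise we follow one of the tangencies it counts, and the stability principle gives (B). To finish, choose small intervals $J_j$ around $\be(p_j)$, then a small interval $I$ around $\al(p)$, and then $\mathcal O$. The lower bounds by $\e_0$ follow from compactness. The value $c_0$ is attained because $c'\ne0$ for $\psi_0$.
\end{proof}

\subsection{Step 3: the response to a singular perturbation}

\begin{lem}\label{l:chain}
Let $N\ge2+\max_j(k_j,\hat k_j)$, and consider an $N$--tame family of pairs $(V,\psi)$ as in Lemma \ref{l:conf}. Assume that $\mu(\psi)$ vanishes where $|d-c_0|>\e_0$. Let $\iota_j=\pm1$ be the sign for which $d=\iota_j\psi\pmod{2\pi}$ in $I\times J_j$. Then for each $j$, uniformly,
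\[
c^{(N+1)}(\al)=\iota_j\,\p_\al^{N+1}\psi(\al,\be_j(\al))+O(1).
\]
\end{lem}

\begin{proof}
Write $k=k_j$. On the curve $\be=\be_j(\al)$ we have $\p_\be^l\psi=0$ for $1\le l\le k$. Differentiating along the curve, we find by induction on $i$ that $\p_\al^i\p_\be^l\psi=0$ there whenever $l\ge1$ and $i+l\le k$. Therefore, on the curve,
\begin{equation}\label{curve}
\p_\be^k\psi=0,\qquad c^{(k)}=\iota_j\p_\al^k\psi .
\end{equation}
We use Lemma \ref{l:ray}(i) throughout. The first identity and the bound $|\p_\be^{k+1}\psi|\ge\e_0$ show that $\be_j$ is bounded in $C^{N-k}$. The second identity then shows that $c$ is bounded in $C^N$.

Differentiate both identities $N+1-k$ times. The first gives $\be_j^{(N+1-k)}=O(1+|\p_\be^{N+1}\psi|)$. The second then gives
\[
c^{(N+1)}=\iota_j\p_\al^{N+1}\psi+O(1+|\p_\be^{N+1}\psi|).
\]
It remains to bound $\p_\be^{N+1}\psi$ on the curve.

In case (A), we have $|\psi_\al|\ge\e_0$ on the support of $h$ along the line $\be=\be_j(\al)$. The bound follows from Lemma \ref{l:ray}(ii) and (iii).

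In case (B), the argument based on \eqref{curve} shows that $\hat c_j$ is also bounded in $C^N$. We have $\hat c_j'\,\be_j'=c'$ and $|c'|\ge2\e_0$, and both factors are bounded. So both are bounded away from zero, and $\be_j=\hat c_j^{-1}\circ c$ is bounded in $C^N$. Differentiating $\psi_\be(\al,\be_j(\al))=0$ exactly $N$ times now gives $(\be_j')^N\p_\be^{N+1}\psi=O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gen}]
By Lemma \ref{l:fort}, there are $N$ and $\delta_0>0$ such that $\NN_A(V)$ meets $\mathcal O$ whenever $V\in\VV_m$ and $\|V-V_0\|_{C^N}<\delta_0$. We may increase $N$ so that it is even, at least $4$, and as large as Lemma \ref{l:chain} requires.

Fix $\varrho\in C_c^\infty(-1,1)$ with $\varrho\ge0$ and $\varrho(0)>0$. For small $\eta>0$ put $\varrho_\eta(y)=\eta^{-1}\varrho((y-c_0)/\eta)$. Let $\zeta\in C_c^\infty(0,\pi)$ equal $1$ near $c_0$. Let $U_\eta$ be the even, $2\pi$--periodic function given on $[0,\pi]$ by
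\[
U_\eta(y)=\delta\,\zeta(y)\int_0^y\frac{(y-y')^N}{N!}\varrho_\eta(y')\,dy' .
\]
Then $\|U_\eta\|_{C^N}\lesssim\delta$, uniformly in $\eta$. Fix $\delta>0$ so small that this norm is less than $\delta_0/2$ and $V_0+U_\eta\in\VV_m$.

Since $\GG_n$ is dense, there are $V_\eta\in\GG_n$ with $V_\eta-V_0-U_\eta\to0$ in $C^\infty$ as $\eta\to0$. For small $\eta$ choose $\psi=\psi_\eta\in\NN_A(V_\eta)\cap\mathcal O$. This family is $N$--tame, where $\mu$ is the odd periodic extension of $\delta\varrho_\eta$. Because $N$ is even,
\begin{equation}\label{sign}
\iota_jh=\delta r^2a^{-1}\varrho_\eta(d)\,\psi_t^N\gtrsim\varrho_\eta(d)\qquad\text{in }I\times J_j .
\end{equation}

Choose $\al_\eta\in I$ with $c(\al_\eta)=c_0$, and work on the line $\al=\al_\eta$. By Lemma \ref{l:conf}(iii) and Lemma \ref{l:ray}(ii), the integral of $|h|$ outside $\bigcup J_j$ is $O(1)$. In $J_j$ we have $|d-c_0|\lesssim|\be-\be_j(\al_\eta)|^2$. Hence $\varrho_\eta(d)\gtrsim\eta^{-1}$ on an interval of length $\gtrsim\eta^{1/2}$ on each side of $\be_j(\al_\eta)$.

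At the first tangency, combine Lemma \ref{l:chain} with the first formula in Lemma \ref{l:ray}(iii). The only box met by the integral is $I\times J_1$. By \eqref{sign},
\[
c^{(N+1)}(\al_\eta)\le-C^{-1}\eta^{-1/2}+C .
\]
At the last tangency, use the second formula instead. The only box met by the integral is $I\times J_s$, and so
\[
c^{(N+1)}(\al_\eta)\ge C^{-1}\eta^{-1/2}-C .
\]
These inequalities are incompatible for small $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $\GG=\bigcap_{n\in\Z}(\GG_n\cap\GG_n')$. By time reversal it suffices to consider $t\to+\infty$. By Proposition \ref{p:comp}, the continuous curve $b(t)$ has a nonempty, compact, connected limit set. This set consists of data of non--radiative solutions whose energy is at most that of $\vec\psi$.

In case (a), Proposition \ref{p:small} shows that the limit set is a single stationary solution. It also gives the uniqueness statement, since stationary solutions are non--radiative. In case (b), the limit set is a single stationary solution by Propositions \ref{p:gen} and \ref{p:stat}. In both cases we obtain a stationary solution $Q$ and a free Klein--Gordon wave $w_L$ on $\R^{1+5}$ such that
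\[
\|\vec w(t)-(w_Q,0)-\vec w_L(t)\|_\HH\to0 .
\]

It remains to deduce \eqref{scat}, with $\varphi_L=rw_L$. By Hardy's inequality, multiplication by $r$ maps $\HH$ boundedly into $H^1\times L^2(\R^3)$. For $r\ge2$ we have $\Phi-r\psi=\int_0^\psi(a-r)\,dy$ and $0\le a-r\le S/r$. So by \eqref{ends}, the $H^1\times L^2$ norm of $\vec\psi(t)-r\vec w(t)$ on $r>R$ is $O(R^{-2})$, uniformly in $t$. The same holds for $Q-rw_Q$.

On $r<R$ the energy of $w_L(t)$ tends to zero, by \eqref{disp} and density. Hence $(\Phi,\Phi_t)\to(\Phi_Q,0)$ in $H^1\times L^2(0,R)$, and $\psi(t)\to Q$ uniformly there. By \eqref{der} and dominated convergence, $r\psi_t\to0$ and $r\psi_r\to rQ'$ in $L^2(0,R)$. Letting $R\to\infty$ completes the proof. \qed

\end{document}
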